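\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\def\C{{\mathbb C}}
\def\sg{\mathfrak S}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cX{\mathcal X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{The entanglement cost of antisymmetric states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the entanglement cost of the antisymmetric state on $\C^d\otimes\C^d$ is exactly one ebit for every $d\ge 2$. The proof controls a sum of conditional entropies by the eigenvalues of the Garnir operator on two-column tabloids. More generally, we show that the channel which keeps $k$ out of $N$ fermions has additive minimal output entropy on its tensor powers, and we find all the minimizers. These results extend a theorem of Yura for $d=3$ and raise the lower bound $\log_2(4/3)$ of Christandl, Schuch and Winter to its optimal value.
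\end{abstract}

\maketitle

\section{Introduction} \label{intro}

The entanglement cost of a bipartite quantum state is the number of ebits per copy needed to prepare many copies of it by local operations and classical communication. It is given by a limit over tensor powers, and this limit has been evaluated in few cases. Here we evaluate it for the antisymmetric state.

All Hilbert spaces in this paper are finite dimensional, and $\log$ is to base $2$. A {\em state} is a positive semidefinite operator $\rho$ of trace $1$, and its {\em entropy} is $S(\rho):=-\Tr\rho\log\rho$. When a state on a tensor product is understood, $S(A)$ denotes the entropy of its marginal on a set $A$ of tensor factors, and $S(A|E):=S(AE)-S(E)$. We write $[n]:=\{1,\dots,n\}$.

The {\em entanglement of formation} of a state $\rho$ on $\cH_A\otimes\cH_B$ is
$$E_F(\rho):=\min\sum_j p_j\,S\big(\Tr_B|\psi_j\rangle\langle\psi_j|\big),$$
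where the minimum is over all ways of writing $\rho=\sum_jp_j|\psi_j\rangle\langle\psi_j|$ as a mixture of pure states. By a theorem of Hayden, Horodecki and Terhal \cite{HHT}, the {\em entanglement cost} is
\begin{equation}\label{costeq}
E_C(\rho)=\lim_{r\to\infty}\tfrac1r\,E_F(\rho^{\otimes r}).
\end{equation}
The limit cannot be dropped, since $E_F$ is not additive \cite{Ha,Sho}.

Let $\cH=\C^d$, and let $\wedge^N\cH\subseteq\cH^{\otimes N}$ be the space of antisymmetric tensors. We call the $N$ tensor factors {\em particles}. A {\em Slater determinant} is a unit vector proportional to some $v_1\wedge\dots\wedge v_N$. Its marginal on $k$ particles has $\binom Nk$ nonzero eigenvalues, all equal. The {\em antisymmetric state} $\alpha_d$ is the normalized projection of $\cH\otimes\cH$ onto $\wedge^2\cH$.

The state $\alpha_d$ is a mixture of Slater determinants, so $E_C(\alpha_d)\le1$. The one-particle marginal of a unit vector in $\wedge^2\cH$ has no eigenvalue above $1/2$, so $E_F(\alpha_d)=1$. This argument already breaks down for two copies.

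\vspace{.1in}\noindent {\bf Example:} Let $\psi\in\wedge^2\cH\otimes\wedge^2\cH$ be proportional to $\sum_{a<b}(e_a\wedge e_b)\otimes(e_a\wedge e_b)$, where $e_1,\dots,e_d$ is the standard basis. Keep one particle from each copy. The resulting marginal has the eigenvalues
$$\frac{d-1}{2d}\ \ \text{(once)},\qquad \frac1{2d(d-1)}\ \ \text{($d^2-1$ times)}.$$
The first of these tends to $1/2$ as $d\to\infty$, while a product of two Slater determinants gives $1/4$. Grudka, Horodecki and Pankowski \cite{GHP} used this vector to disprove additivity for R\'enyi entropies of every order greater than $2$.
\vspace{.1in}

The cost of $\alpha_d$ has been studied since 2002. Shimono \cite{Shi} obtained a positive lower bound, Yura \cite{Yu} proved that $E_C(\alpha_3)=1$, and Matsumoto and Yura \cite{MY} extended Yura's method to $\wedge^{d-1}\C^d$. Christandl, Schuch and Winter \cite{CSW} proved by linear programming that
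\begin{equation}\label{csweq}
E_C(\alpha_d)\ge\log\tfrac43\approx0.415\qquad\text{for all } d.
\end{equation}
They also showed that the squashed entanglement and the distillable key of $\alpha_d$ are $O(1/d)$. To our knowledge, (\ref{csweq}) is the best lower bound available for large $d$, and the value of $E_C(\alpha_d)$ was not known for any $d\ge4$. Our main result determines it.

\begin{theorem}\label{mainth}
For all $d\ge2$ and $r\ge1$ we have $E_F(\alpha_d^{\otimes r})=r$. Hence
$$E_C(\alpha_d)=1.$$
Moreover, every state supported on $\wedge^2\C^d$ has entanglement cost at least $1$.
\end{theorem}

Theorem~\ref{mainth} comes from an entropy inequality, which is the case $N=2$, $k=1$ of Theorem~\ref{localth} below. It says that if the marginal on $AB$ of a state on $ABE_1E_2E_3$ is supported on $\wedge^2\cH$, then
\begin{equation}\label{threeeq}
S(A|E_1)+S(A|E_2)+S(A|E_3)\ge3.
\end{equation}
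To see how this is used, take a unit vector in $(\wedge^2\cH)^{\otimes r}$, with particles $A_i,B_i$ in the $i$th copy. Exchanging $A_j$ with $B_j$ changes only the sign of the vector. So the chain rule expands $S(A_1\cdots A_r)$ in three ways,
$$\sum_iS(A_i|A_{<i})=\sum_iS(A_i|A_{>i})=\sum_iS(A_i|B_{<i}).$$
For each $i$ the three conditioning systems are disjoint, and (\ref{threeeq}) gives $S(A_1\cdots A_r)\ge r$. Single-copy bounds of this kind underlie the squashed entanglement of Christandl and Winter \cite{CW}, which involves two conditioning systems. The third one is essential here. A Slater determinant of $d$ particles, with $d$ even and $d/2-1$ particles in each of $E_1$ and $E_2$, has $S(A|E_1)=S(A|E_2)=\log\frac{d+2}d$; see \cite{CSW}.

Our proof of (\ref{threeeq}) rests on an idea of Friedmann, Hanlon and Wachs \cite{FHW}. To obtain a presentation of Specht modules, they regarded the Garnir relation that exchanges an entire column as a linear operator on two-column tabloids, and computed its eigenvalues. They needed only its kernel. We use the fact that the eigenvalues of the exchange alternate in sign and decrease in absolute value, so that its spectrum lies in a lopsided interval. We construct a Hermitian form that can be written as an exchange in two ways, with opposite signs, and the two intervals then force an entropy gap.

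Several other ingredients have precedents. The eigenvalues of the partial swap on $\wedge^2\cH\otimes\wedge^2\cH$ are the input to the linear program of \cite{CSW}. Christiansen \cite{Ch} exploited the sign carried by odd fermionic operators to bound two-particle marginals. We express conditional entropy through the relative modular operator, as Nielsen and Petz do in \cite{NP}. Our two evaluations of one form are related to the proof of weak monotonicity by Lin, Kim and Hsieh \cite{LKH}.

In the next section we state a version of Theorem~\ref{mainth} for any number of particles, together with its cases of equality. We reduce it to an inequality about a single copy, which we then prove.

\section{The proof of Theorem~\ref{mainth}: reduction to the one-site case}

We refer to the $r$ factors of $(\wedge^N\cH)^{\otimes r}$ as {\em sites}. Given a state on this space, let $S_k$ be the entropy of its marginal on $k$ particles from each site. A permutation of the particles within a site acts by a sign, so it does not matter which particles are chosen. Theorem~\ref{mainth} will follow from the case $N=2$ of the next result.

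\begin{theorem}\label{mainth2}
Let $1\le k<N\le d$ and $r\ge1$. Every state on $(\wedge^N\cH)^{\otimes r}$ satisfies
\begin{equation}\label{maineq}
S_k\ge r\log\binom Nk .
\end{equation}
Equality holds if and only if the state is a tensor product of $r$ Slater determinants.
\end{theorem}

For $r=1$, inequality (\ref{maineq}) is the bound conjectured by Carlen, Lieb and Reuvers \cite{CLR,Re1}; see \cite{Ch,Vi} for estimates up to an additive constant, and \cite{Re2} for the removal of one particle under other permutation symmetries. Our concern is that the bound holds for all $r$, which does not follow from the case $r=1$.

\begin{corollary}\label{costcor}
Let $1\le k<N\le d$.
\begin{enumerate}
\item Regard a state $\rho$ on $\wedge^N\cH$ as a bipartite state on $\wedge^k\cH\otimes\wedge^{N-k}\cH$. Then $E_F(\rho^{\otimes r})\ge r\log\binom Nk$ for all $r$, and so $E_C(\rho)\ge\log\binom Nk$. Both are equalities when $\rho$ is a mixture of Slater determinants.
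\item The channel $\Phi$ that traces out $N-k$ particles of a state on $\wedge^N\cH$ has classical capacity $\log\binom dk-\log\binom Nk$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each vector in a decomposition of $\rho^{\otimes r}$ lies in $(\wedge^N\cH)^{\otimes r}$, so (\ref{maineq}) and (\ref{costeq}) give the inequalities in (1). If $\rho$ is a mixture of Slater determinants, then $\rho^{\otimes r}$ is a mixture of products of them, which gives equality.

The classical capacity is the limit of $1/r$ times the Holevo capacity of $\Phi^{\otimes r}$ \cite{Ho,SW}. By (\ref{maineq}) that Holevo capacity is at most $r\log\binom dk-r\log\binom Nk$. The uniform ensemble of products of the normalized vectors $e_{a_1}\wedge\dots\wedge e_{a_N}$ attains this value, because its average output is maximally mixed on $(\wedge^k\cH)^{\otimes r}$.
\end{proof}

Theorem~\ref{mainth} is part (1) for $N=2$ and $k=1$.

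We now state the one-site inequality to which Theorem~\ref{mainth2} reduces. Let $\cK$ be a tensor product of finitely many Hilbert spaces. For a state on $\wedge^N\cH\otimes\cK$, write $A^k$ for the first $k$ particles.

\begin{theorem}\label{localth}
Let $N\ge2$ and $1\le k\le(N+1)/2$, and put
$$c:=\frac{N-k+1}k.$$
Suppose that a set $E_K$ of tensor factors of $\cK$ is given for each $K\in\binom{[N+1]}k$, and that $E_K\cap E_L=\emptyset$ whenever $K\cap L=\emptyset$. Then every state on $\wedge^N\cH\otimes\cK$ satisfies
\begin{equation}\label{localeq}
\binom{N+1}k^{-1}\sum_K\Big(S(A^kE_K)-S(A^{k-1}E_K)\Big)\ge\log c .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{mainth2}, assuming Theorem~\ref{localth}]
First consider a pure state. Then $S_k=S_{N-k}$ and $S_0=0$. So (\ref{maineq}) will follow once we show that
\begin{equation}\label{stepeq}
S_k-S_{k-1}\ge r\log\frac{N-k+1}k\qquad\text{for }1\le k\le N/2.
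\end{equation}

Fix such a $k$. For $J\subseteq[r]$, let $f(J)$ be the entropy of the marginal on $k$ particles from each site in $J$ and $k-1$ particles from each of the other sites. For $i\in[r]$ and $u\in[0,1]$, define
$$h_i(u):=\mathbb E\big[f(J\cup\{i\})-f(J)\big],$$
where the random set $J\subseteq[r]\setminus\{i\}$ contains each element independently with probability $u$. The function $h_i$ is a polynomial. Strong subadditivity \cite{LR} says that $S(A|EE')\le S(A|E)$. Hence $f(J\cup\{i\})-f(J)$ can only decrease as $J$ grows, and $h_i$ is nonincreasing. The mean of $f$ on a random subset of $[r]$ of density $u$ has derivative $\sum_ih_i(u)$. Therefore
\begin{equation}\label{chaineq}
S_k-S_{k-1}=\sum_{i=1}^r\int_0^1h_i(u)\,du .
\end{equation}

Now fix $i$, and let the tensor factors of $\cK$ be the particles of the other sites. For each $j\ne i$ choose $x_j\in[N+1]$, and label the $N$ particles of site $j$ by the elements of $[N+1]\setminus\{x_j\}$. Let $E_K$ consist of all particles outside site $i$ whose label is in $K$. These sets satisfy the hypothesis of Theorem~\ref{localth}. The set $E_K$ contains $k$ particles of site $j$ if $x_j\notin K$, and $k-1$ particles otherwise. Thus, with $J_K:=\{j\ne i:x_j\notin K\}$,
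\begin{equation}\label{labeleq}
\binom{N+1}k^{-1}\sum_K\big(f(J_K\cup\{i\})-f(J_K)\big)\ge\log c .
\end{equation}

We average this over a random choice of the $x_j$. Draw a probability vector $y=(y_1,\dots,y_{N+1})$ from the Dirichlet distribution with all parameters equal to $1/k$, and then draw the $x_j$ independently from $y$. Given $y$, the set $J_K$ contains each $j\neq i$ independently with probability $\sum_{x\notin K}y_x$. This sum has the Beta distribution with parameters $(N+1-k)/k=c$ and $k/k=1$, which is the distribution of $u^{1/c}$ for $u$ uniform on $[0,1]$. So every summand in (\ref{labeleq}) has mean $\int_0^1h_i(u^{1/c})\,du$. Since $c\ge1$, we have $u\le u^{1/c}$, and hence
\begin{equation}\label{domeq}
\int_0^1h_i(u)\,du\ \ge\ \int_0^1h_i(u^{1/c})\,du\ \ge\ \log c .
\end{equation}
Together with (\ref{chaineq}), this proves (\ref{stepeq}).

Suppose that a pure state gives equality in (\ref{maineq}). Then (\ref{stepeq}) is an equality for $k=1$, where $c=N$, and so are both inequalities in (\ref{domeq}) for every $i$. Thus $h_i(u)=h_i(u^{1/N})$ for all $u$. Iterating and using continuity shows that $h_i$ is constant, so $h_i(0)=\log N$. But $h_i(0)$ is the entropy of the one-particle marginal $\gamma$ of site $i$. By the Pauli principle no eigenvalue of $\gamma$ exceeds $1/N$, so $\gamma$ has rank exactly $N$. The marginal of site $i$ is supported on the $N$th exterior power of the range of $\gamma$, which is a line. It is therefore a Slater determinant, and the state is a product of Slater determinants. Such products clearly give equality.

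For mixed states, (\ref{maineq}) follows from concavity of the entropy. By strict concavity, equality forces all the pure components to be products of Slater determinants with the same marginal. A Slater determinant is determined up to phase by its $k$-particle marginal, so the state is then pure.
\end{proof}

The rest of this section is devoted to Theorem~\ref{localth}. We begin with the operator of \cite{FHW}. For $m\le n$, let $V_{n,m}$ be the space of column tabloids with two columns, of lengths $n$ and $m$. It is spanned by the fillings of these columns with $1,\dots,n+m$, subject to antisymmetry within each column. As an $\sg_{n+m}$-module it is the direct sum of the Specht modules $S^{2^j1^{n+m-2j}}$ for $0\le j\le m$. The {\em Garnir operator} $\varphi$ subtracts from a tabloid the $\binom nm$ tabloids obtained by exchanging its second column with $m$ entries of its first column, keeping vertical order.

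\begin{theorem}[{\cite[Theorem 2.5]{FHW}}]\label{eigens}
On the summand $S^{2^j1^{n+m-2j}}$ of $V_{n,m}$, the operator $\varphi$ is the scalar $1-(-1)^{m-j}\binom{n-j}{m-j}$.
\end{theorem}

We need this operator in two other forms. Let $\pi:=(1,m+1)(2,m+2)\cdots(m,2m)$ act on $\cH^{\otimes(m+n)}$ by permuting the factors.
\begin{itemize}
\item Let $\Sigma_{m,n}$ be the compression of $(-1)^m\pi$ to $\wedge^m\cH\otimes\wedge^n\cH$.
\item Let $G_{m,n}$ be the matrix indexed by $\binom{[m+n]}m$ whose $(K,L)$ entry is $\binom nm^{-1}$ if $K\cap L=\emptyset$, and is $0$ otherwise.
\end{itemize}
Both are Hermitian. The first fixes every vector in $\wedge^{m+n}\cH$, and the second fixes the constant vectors.

\begin{corollary}\label{eigencor}
For $0\le m\le n$ with $n\ge1$, the eigenvalues of $\Sigma_{m,n}$ and of $G_{m,n}$ lie in the interval $[-m/n,\,1]$.
\end{corollary}

\begin{proof}
Let $P\in\C\sg_{m+n}$ be the idempotent that antisymmetrizes over $\sg_m\times\sg_n$, and set $\xi:=(-1)^mP\pi P$. The left ideal $\C\sg_{m+n}P$ is the module $V_{n,m}$, and right multiplication by $P\pi P$ is the average of the exchanges, namely $(1-\varphi)/\binom nm$. By Theorem~\ref{eigens}, we therefore have $\prod_{j=0}^m(\xi-\theta_jP)=0$ in the group algebra, where
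$$\theta_j:=(-1)^j\binom{n-j}{m-j}\Big/\binom nm=(-1)^j\prod_{l=0}^{j-1}\frac{m-l}{n-l}.$$
Letting this identity act on $\cH^{\otimes(m+n)}$ shows that the eigenvalues of $\Sigma_{m,n}$ are among the $\theta_j$.

The automorphism $g\mapsto\sgn(g)g$ takes $P$ to the symmetrizer $P_+$ and takes $\xi$ to $P_+\pi P_+$. Right multiplication by the latter on $\C\sg_{m+n}P_+$, which is the permutation module on $m$-subsets, is $G_{m,n}$. So the eigenvalues of $G_{m,n}$ are also among the $\theta_j$. Finally, $\theta_0=1$ and $|\theta_j|\le m/n$ for $j\ge1$.
\end{proof}

\begin{rem}
The matrix $G_{m,n}$ is the normalized adjacency matrix of a Kneser graph, whose spectrum is classical \cite{Lo}.
\end{rem}

The next lemma turns two spectral intervals into a bound on a logarithm. For a Hermitian form $Q$ we abbreviate $Q(x,x)$ to $Q(x)$.

\begin{lemma}\label{formlem}
Let $Q_1,Q_2,T$ be Hermitian forms on a finite dimensional space $\cX$, with $Q_1$ and $Q_2$ positive definite. Define $\Delta$ by $Q_2(x,y)=Q_1(x,\Delta y)$. Suppose that for some $c\ge1$,
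\begin{equation}\label{hypeq}
-\tfrac1c\,Q_1\le T\le Q_1\qquad\text{and}\qquad-\tfrac1c\,Q_2\le-T\le Q_2 .
\end{equation}
If $Q_1(a)=T(a)=1$, then $Q_1\big(a,(\log\Delta)a\big)\ge\log c$.
\end{lemma}

We postpone its proof and first apply it.

\begin{proof}[Proof of Theorem~\ref{localth}]
After adding one more factor to $\cK$, we may assume that the state is pure, given by a unit vector $\Psi\in\wedge^N\cH\otimes\cK$. Let $\cK_K$ be the tensor product of the factors in $E_K$. Let $\sigma_K$ and $\tau_K$ be the marginals on $A^kE_K$ and $A^{k-1}E_K$, with supports
$$\mathcal S_K\subseteq\wedge^k\cH\otimes\cK_K\qquad\text{and}\qquad\mathcal T_K\subseteq\wedge^{k-1}\cH\otimes\cK_K .$$
We apply Lemma~\ref{formlem} to the space
$$\cX:=\bigoplus_K\bigoplus_{b=1}^d\Hom(\mathcal S_K,\mathcal T_K),$$
whose elements we write as $X=(X_{K,b})$. Each $X_{K,b}$ is extended by zero to a map $\cH^{\otimes k}\otimes\cK_K\to\cH^{\otimes(k-1)}\otimes\cK_K$. Set
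\begin{align*}
Q_1(X,Y)&:=\sum_{K,b}\Tr\big(X_{K,b}^*\,Y_{K,b}\,\sigma_K\big),\\
Q_2(X,Y)&:=\sum_{K,b}\Tr\big(X_{K,b}^*\,\tau_K\,Y_{K,b}\big).
\end{align*}
These forms are positive definite, and $(\Delta Y)_{K,b}=\tau_KY_{K,b}\,\sigma_K^{-1}$, with the inverse taken on $\mathcal S_K$. Consequently
$$\big((\log\Delta)Y\big)_{K,b}=(\log\tau_K)\,Y_{K,b}-Y_{K,b}\log\sigma_K .$$

Let $\iota_b$ be the contraction of the $k$th particle with the basis vector $e_b$. Then $\sum_b\iota_b^*\iota_b=1$ and $\sum_b\iota_b\sigma_K\iota_b^*=\tau_K$. The second identity shows that $\iota_b$ maps $\mathcal S_K$ into $\mathcal T_K$. So we may define $a\in\cX$ by
$$a_{K,b}:=\binom{N+1}k^{-1/2}\,\iota_b|_{\mathcal S_K}.$$
The two identities give $Q_1(a)=1$ and
$$Q_1\big(a,(\log\Delta)a\big)=\binom{N+1}k^{-1}\sum_K\big(\Tr\tau_K\log\tau_K-\Tr\sigma_K\log\sigma_K\big),$$
which is the left side of (\ref{localeq}). It remains to construct a form $T$ that satisfies (\ref{hypeq}) and has $T(a)=1$.

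For $X\in\cX$, let $X_{K,b}$ act on $A^kE_K$ and let its adjoint act on $A^{k-1}E_K$. This gives vectors
\begin{align*}
w_{K,b}&:=X_{K,b}\Psi\ \in\ \wedge^{k-1}\cH\otimes\wedge^{N-k}\cH\otimes\cK,\\
w'_{K,b}&:=X_{K,b}^*\Psi\ \in\ \wedge^{k}\cH\otimes\wedge^{N-k+1}\cH\otimes\cK .
\end{align*}
The families $w=(w_{K,b})$ and $w'=(w'_{K,b})$ satisfy $\|w\|^2=Q_1(X)$ and $\|w'\|^2=Q_2(X)$. Let $G:=G_{k,N-k+1}$ act on the index $K$, and define
\begin{equation}\label{Teq}
T(X):=\big\langle w,(G\otimes\Sigma_{k-1,N-k})\,w\big\rangle ,
\end{equation}
where the operator acts as the identity on $\cK$ and on the index $b$. Since $w$ is linear in $X$, this defines a Hermitian form. For $X=a$, the vector $w_{K,b}$ does not depend on $K$ and is antisymmetric in all of its $N-1$ particles. So $w$ is fixed by the operator in (\ref{Teq}), and $T(a)=1$.

We claim that $T$ has a second expression, with the opposite sign:
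\begin{equation}\label{flipeq}
-T(X)=\big\langle w',(G\otimes\Sigma_{k,N-k+1})\,w'\big\rangle .
\end{equation}
To prove it, write $\Psi_{k,k-1}$ and $\Psi_{k-1,k}$ for $\Psi$ with its first $2k-1$ particles grouped into two blocks of the indicated sizes. Let $F$ be the map that interchanges two such blocks, whatever their sizes. Since $k(k-1)$ is even, $F$ takes each of $\Psi_{k,k-1}$ and $\Psi_{k-1,k}$ to the other.

Fix $b$ and disjoint sets $K,L$, and put $M:=X_{K,b}$ and $R:=X_{L,b}$. A subscript $1$ or $2$ will indicate the block on which a map acts. The maps $M_1^*$ and $R_2$ act on different blocks and on the disjoint systems $E_K$ and $E_L$, so they commute. Hence
\begin{align*}
\langle w_{K,b},Fw_{L,b}\rangle
&=\langle M_1\Psi_{k,k-1},\,R_2\Psi_{k-1,k}\rangle\\
&=\langle R_2^*\Psi_{k,k-1},\,M_1^*\Psi_{k-1,k}\rangle
=\langle w'_{L,b},Fw'_{K,b}\rangle .
\end{align*}
On the left, $F$ exchanges two blocks of size $k-1$, and it compresses to $(-1)^{k-1}\Sigma_{k-1,N-k}$. On the right, it exchanges two blocks of size $k$, and it compresses to $(-1)^k\Sigma_{k,N-k+1}$. The matrix $G$ is symmetric and is supported on disjoint pairs. Multiplying by $G_{KL}$ and summing over $K$, $L$ and $b$ therefore gives (\ref{flipeq}).

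Because $k-1\le N-k$, we have
$$\frac{k-1}{N-k}\le\frac k{N-k+1}=\frac1c .$$
By Corollary~\ref{eigencor}, each of $G$, $\Sigma_{k-1,N-k}$ and $\Sigma_{k,N-k+1}$ has its spectrum in $[-1/c,1]$. As $c\ge1$, this interval is closed under multiplication, so it also contains the spectra of the tensor products in (\ref{Teq}) and (\ref{flipeq}). These two equations now give the two halves of (\ref{hypeq}), and Lemma~\ref{formlem} yields (\ref{localeq}).
\end{proof}

To prove the lemma, we dilate to a pair of reflections, which can be analyzed as in Halmos's theory of two subspaces \cite{Hal}.

\begin{proof}[Proof of Lemma~\ref{formlem}]
Give $\cX$ the inner product $\frac12(Q_1+Q_2)$, and identify forms with Hermitian operators. Then $Q_1=1-Z$ and $Q_2=1+Z$, where $Z:=(\Delta-1)(\Delta+1)^{-1}$ has its spectrum in $(-1,1)$. Put
$$U:=Z+T,\qquad V:=Z-cT .$$
The four inequalities in (\ref{hypeq}) say exactly that $-1\le U\le1$ and $-1\le V\le1$. Since $\langle a,(1-U)a\rangle=Q_1(a)-T(a)=0$, we have $Ua=a$. Also,
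$$Z=pU+qV,\qquad\text{where }\ p:=\frac c{c+1},\quad q:=\frac1{c+1}.$$
Let $\kappa:=p-q$. Then $0\le\kappa<1$, $2p=1+\kappa$, $p^2-q^2=\kappa$ and $c=\frac{1+\kappa}{1-\kappa}$.

For $0<s<1$ define
$$\phi_s(z):=\frac z{1-s^2z^2},\qquad\psi_s(z):=(1-z)\big(\phi_s(z)-\phi_s(\kappa)\big).$$
From $\ln\frac{1+z}{1-z}=2\int_0^1\phi_s(z)\,ds$ and $Q_1(a)=1$ we get
$$Q_1\big(a,(\ln\Delta)a\big)-\ln c=2\int_0^1\langle a,\psi_s(Z)a\rangle\,ds .$$
So it suffices to show that $\langle a,\psi_s(Z)a\rangle\ge0$ for each $s$.

On $\cX\oplus\cX$ define
$$\hat U:=\begin{pmatrix}U&\sqrt{1-U^2}\\ \sqrt{1-U^2}&-U\end{pmatrix},\qquad
\hat V:=\begin{pmatrix}V&\sqrt{1-V^2}\\ \sqrt{1-V^2}&-V\end{pmatrix},$$
and let $\hat Z:=p\hat U+q\hat V$ and $\hat a:=(a,0)$. Then $\hat U$ and $\hat V$ are Hermitian involutions, $\hat U\hat a=\hat a$, and the upper left block of $\hat Z$ is $Z$. By the Schur complement formula, the upper left block of the inverse of a positive definite matrix dominates the inverse of its upper left block. Hence
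$$\langle a,(1\pm sZ)^{-1}a\rangle\le\langle\hat a,(1\pm s\hat Z)^{-1}\hat a\rangle .$$
Now
$$\psi_s(z)=\frac1{s^2}-(1-z)\phi_s(\kappa)-\frac{1-s}{2s^2}\cdot\frac1{1-sz}-\frac{1+s}{2s^2}\cdot\frac1{1+sz},$$
in which the first two terms are affine in $z$ and the last two have negative coefficients. It follows that
\begin{equation}\label{dileq}
\langle a,\psi_s(Z)a\rangle\ge\langle\hat a,\psi_s(\hat Z)\hat a\rangle .
\end{equation}

Expanding $(\hat Z-p\hat U)^2=q^2$ gives
\begin{equation}\label{antieq}
\hat Z^2+\kappa=p\,(\hat Z\hat U+\hat U\hat Z).
\end{equation}
In particular, $\hat Z^2$ commutes with $\hat U$. Each eigenspace of $\hat Z^2$ is thus invariant under both $\hat U$ and $\hat Z$. The right side of (\ref{dileq}) is therefore a sum of terms $\langle v,\psi_s(\hat Z)v\rangle$, where $\hat Uv=v$ and $\hat Z^2v=\zeta^2v$. We may take $\kappa\le\zeta\le1$, because $(p-q)\|x\|\le\|\hat Zx\|\le\|x\|$ for all $x$.

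For such a vector $v$, equation (\ref{antieq}) gives $\langle v,\hat Zv\rangle=\frac{\zeta^2+\kappa}{1+\kappa}\|v\|^2$. Hence
$$\langle v,(1-\hat Z)v\rangle=\frac{1-\zeta^2}{1+\kappa}\|v\|^2,\qquad
\langle v,(1-\hat Z)\hat Zv\rangle=\kappa\,\frac{1-\zeta^2}{1+\kappa}\|v\|^2 .$$
Since $\phi_s(\hat Z)v=(1-s^2\zeta^2)^{-1}\hat Zv$, we conclude that
$$\langle v,\psi_s(\hat Z)v\rangle=\kappa\,\frac{1-\zeta^2}{1+\kappa}\left(\frac1{1-s^2\zeta^2}-\frac1{1-s^2\kappa^2}\right)\|v\|^2\ \ge\ 0 .$$
This proves the lemma, and with it Theorems~\ref{localth}, \ref{mainth2} and~\ref{mainth}.
\end{proof}

\vspace{.1in}\noindent {\it Final Remarks.} The R\'enyi entropy of order $\beta\in[0,1)$ is at least the von Neumann entropy, and the two agree on the marginals of products of Slater determinants. So (\ref{maineq}) holds, and is sharp, for all R\'enyi orders $\beta\le1$. When $N=2$, the example in Section~\ref{intro} shows that it fails for each $\beta>2$ once $d$ is large. Does it hold for $1<\beta\le2$? Our argument depends on the chain rule and does not decide this.

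The state $\alpha_d$ is an endpoint of the family of Werner states, whose entanglement of formation was computed by Vollbrecht and Werner \cite{VW}. It is natural to ask whether the entanglement cost equals the entanglement of formation throughout this family. For the other entangled Werner states the vector $a$ in our proof has no evident analog, and we do not know the answer.

\end{document}
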